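\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\numberwithin{equation}{section}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}\newcommand{\fu}{\mathfrak u}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cY}{\mathcal Y}
\newcommand{\be}{\mathbf e}\newcommand{\tW}{\widetilde W}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
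\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Cartan--Helgason theorem for arbitrary $K$-types]
{A Cartan--Helgason theorem for arbitrary $K$-types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\fg,\fk)$ be a complex symmetric pair with $\fg$ simple.
We prove a cancellation-free branching rule from $\fg$ to $\fk$: the
irreducible summands of $V(\lambda)|_\fk$ are indexed by explicit alcove
walks, made of reflections and Cayley transforms. The rule is the same in
all types and has no restriction on the highest weights. For the exceptional
quaternionic pairs, $\fk=\mathfrak{sl}(2,\CC)+\fm_c$, Weiske, Yu and Zhang
determined the summands on which $\fm_c$ acts trivially. Our rule determines
all summands, and hence decomposes the $L^2$-sections of every homogeneous
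vector bundle over these symmetric spaces.
\end{abstract}
\subjclass[2020]{17B10, 22E46, 20C08, 43A85}
\maketitle

\section*{Introduction}

\subsection*{The Cartan--Helgason theorem}
In this paper we extend the Cartan--Helgason theorem to all representations
of a symmetric subgroup. Let $G$ be a simply connected simple complex group,
$\theta$ an involution of $G$, and $K=G^\theta$. Write $V(\lambda)$ and
$U(\mu)$ for the irreducible representations of $G$ and $K$, and put
\[
m(\lambda,\mu)=\dim\Hom_K(U(\mu),V(\lambda)).
\]
By Frobenius reciprocity these numbers decompose the sections of homogeneous
vector bundles over the compact symmetric space of $(G,K)$. The
Cartan--Helgason theorem \cite[Ch.~V]{Hel00} computes them for trivial
$U(\mu)$, and Schlichtkrull \cite{Sch84} for one-dimensional $U(\mu)$. For
general $\mu$, Kostant \cite{Kos04} expresses $m(\lambda,\mu)$ as the
dimension of a joint kernel of non-commuting operators on $U(\mu)$. There are
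also formulas with signs, such as Paradan's \cite{Par18}. We look for a set
with exactly $m(\lambda,\mu)$ elements, as in the Littlewood--Richardson rule.

\subsection*{Quaternionic symmetric spaces}
The quaternionic pair of $\fg$ is defined by $\theta=\Int(\beta^\vee(-1))$,
where $\beta$ is the highest root. Here
$\fk=\mathfrak{sl}(2,\CC)_\beta+\fm_c$, and the $K$-types are the products
$\Gamma_m\boxtimes U_{\fm_c}(\nu)$ with $\Gamma_m=S^m(\CC^2)$. Let
$\fh=\mathfrak a+\fh_\fm$ be a maximally split Cartan subalgebra, where $\fm$
is the centralizer of $\mathfrak a$ in $\fk$. The case $\nu=0$ was settled by
Weiske, Yu and Zhang \cite{WYZ23}, using Knapp's work \cite{Kna01} in the
classical types.

\subsection*{Main theorems}
The result we start from is the following. It has a variant for $\fg_2$.

\begin{thmalph}[\cite{WYZ23}]\label{A}
Let $(\fg,\fk)$ be quaternionic of type $F_4$, $E_6$, $E_7$ or $E_8$, and let
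$\alpha_1,\alpha_2$ be the two simple roots nearest to the affine node. Then
$\Gamma_m\boxtimes\mathbf 1$ can occur in $V(\lambda)$ only if $m=2d$,
$\lambda|_{\fh_\fm}=0$, and $\lambda$ is even on the other real simple
coroots. Its multiplicity is then $\max\{0,\lfloor(b_1+b_2-d+2)/2\rfloor\}$,
where $b_i$ is the largest integer $\le\min\{\lambda(\alpha_i^\vee),d\}$ with
the parity of $\lambda(\alpha_i^\vee)$.
\end{thmalph}

We remove the restrictions on the $K$-type and on the pair. The precise
definitions are in Section~\ref{sec:prelim}. A \emph{state} is a $K$-orbit on
the flag variety of $G$ together with a class of weights. Certain states are
called \emph{final}, and a final state $x$ has an explicit weight $\wt(x)$.
Fix a generic segment from $-A_0$ to $A_0+\lambda$, where $A_0$ is the
fundamental alcove. A \emph{walk} carries a state along the segment. At each
wall it passes, folds, or makes a Cayley transform, and it scores $-1$, $0$ or
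$1$ according to Table~\ref{tab:moves}. The walk is \emph{admissible} if its
total score is the number of positive roots.

\begin{thmalph}[See Theorem~\ref{thm:main}]\label{B}
Let $\theta$ be any involution of $G$. Every dominant weight $\mu$ of $K$ is
the weight of exactly one final state $x_\mu$, and
\[
\dim\Hom_K\bigl(U(\mu),V(\lambda)\otimes U(\nu)\bigr)
=\#\{\text{admissible walks of shape $\lambda$ from $x_\nu$ to $x_\mu$}\}.
\]
In particular $V(\lambda)$ contains $U(\mu)$ if and only if there is such a
walk from $x_0$ to $x_\mu$, and $m(\lambda,\mu)$ is the number of these walks.
\end{thmalph}

\begin{thmalph}[See Theorem~\ref{thm:quat}]\label{C}
Let $(\fg,\fk)$ be one of the five exceptional quaternionic pairs. Then
$x_0=(Y_0,-\rho_\fm)$, for an explicit orbit $Y_0$ attached to $\fh$. For all
$\lambda$, $m$ and $\nu$, the multiplicity of
$\Gamma_m\boxtimes U_{\fm_c}(\nu)$ in $V(\lambda)$ is the number of admissible
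walks of shape $\lambda$ from $(Y_0,-\rho_\fm)$ to a state of weight
$\frac m2\beta+\nu$.
\end{thmalph}

These are counting rules and not closed formulas. For $\nu=0$ the count in
Theorem~\ref{C} is evaluated by Theorem~\ref{A}, which we neither use nor
derive again.

\subsection*{Methods}
Using the operators of Lusztig and Vogan \cite{LV83}, we make the states into
a basis of a module over the affine Hecke algebra with parameter $v$. Matrix
coefficients in this module are signed sums over walks. The main step is an
inequality (Proposition~\ref{prop:bound}) which shows that no negative term
has top degree in $v$. At $v=\infty$ we therefore get a module over the
representation ring $R(G)$ whose structure constants count walks. Four
computations in rank one and an orthogonality argument identify it with
$R(K)$.

The idea of reading multiplicities from the top degree terms of folded
galleries comes from the work of Gaussent--Littelmann \cite{GL05}, Schwer
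\cite{Sch06} and Kapovich--Millson \cite{KM08} on weights and tensor products.
Operators attached to the walls along a fixed segment are used by
Lenart--Postnikov \cite{LP07}.

\subsection*{Further questions and related results}
Littelmann's rule \cite{Lit95} treats Levi subgroups. It covers the Hermitian
pairs and the twistor subalgebra $\CC\beta^\vee+\fm_c$, but passing from the
latter to $\fk$ requires a subtraction. Tableau rules are known for
$GL_{2n}\downarrow Sp_{2n}$ \cite{Sun86} and $GL_n\downarrow O_n$
\cite{JK19,Wat21}. Fei \cite{Fei26} has recently obtained polyhedral rules for
$A_{2n-1}\downarrow C_n$ with $n\le5$ and for three exceptional inclusions. We
know of no earlier cancellation-free rule that holds for all symmetric pairs.

Our final states are modelled on Vogan's parametrization of $K$-types by
tempered representations \cite{Vog07}. The closest work is geometric. Chen and
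Yi match $K$-types with local systems on loop symmetric spaces of the dual
group \cite{CY26a} and construct twisted affine Lusztig--Vogan modules
\cite{CY26b}. The resulting relative Satake equivalence is treated in
\cite{CY26b} and by Chen in \cite{Che26}. Our module should be a summand of
theirs, and Proposition~\ref{prop:iso} should be their equivalence at the level
of Grothendieck groups. We do not prove this comparison, and we use none of
their results. What we add is the counting rule and the inequality behind it.
It would be interesting to match admissible walks with components of their
convolution fibres.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} defines the walks. Section~\ref{sec:bound} introduces
the Hecke module and proves the inequality, and Section~\ref{sec:rankone}
contains the computations in rank one. Theorem~\ref{B} is proved in
Section~\ref{sec:proof} and Theorem~\ref{C} in Section~\ref{sec:quat}. The
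Hecke relations are checked in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Orbits on the flag variety}
The facts in this subsection are standard; see \cite{RS90} and
\cite[Ch.~VI]{Kna02}. Fix a $\theta$-stable maximal torus and Borel subgroup
$T\subset B$. Let $\Delta\supset\Delta^+$, $W$, $w_0$, $\rho$ have their usual
meaning. Let $P$ be the weight lattice, $E=P\otimes\RR$ and $N=|\Delta^+|$.
The group $K$ is connected, with Borel subgroup $B\cap K$ and maximal torus
$T_K=T^\theta$. The character group of $T_K$ is $P/(1-\theta)P$, which we
embed in $E^\theta$ by $\frac12(1+\theta)$. Let $\rho_K$ be the half sum of
the positive roots of $K$.

Let $\cY$ be the set of double cosets $Y=KgT$ for which $gTg^{-1}$ is
$\theta$-stable. It is finite and in bijection with $K\backslash G/B$. The
involution $\theta_g=\Int(g)^{-1}\theta\Int(g)$ induces an involution
$\theta_Y$ of $E$. A root $\alpha$ is \emph{real}, \emph{imaginary} or
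\emph{complex} for $Y$ according as $\theta_Y\alpha$ is $-\alpha$, $\alpha$ or
neither. An imaginary root is \emph{compact} if $\theta_g$ fixes its root
space pointwise, and \emph{noncompact} otherwise. The group $W$ acts by
$wY=Kg\dot w^{-1}T$, and $s_\alpha Y=Y$ if $\alpha$ is real or compact.

Let $\alpha$ be real, with root subgroup $G_\alpha\cong SL_2$. Choose
$u\in G_\alpha$ with $u(T\cap G_\alpha)u^{-1}=G_\alpha^{\theta_g}$ and put
$Y'=KguT$. Then $\theta_{Y'}=s_\alpha\theta_Y$, and $\alpha$ is noncompact for
$Y'$. The set $c_\alpha(Y)=\{Y',s_\alpha Y'\}$ does not depend on $u$; it has
one or two elements. These Cayley transforms commute for strongly orthogonal
roots.

We call $Y$ \emph{closed} if $\theta_Y\Delta^+=\Delta^+$. Then
$\theta_Y=\theta$, and $Y=K\dot w_YT$ for a unique $w_Y\in W^\theta$ with
$\dot w_YB\dot w_Y^{-1}\supset B\cap K$. For closed $Y$ and $\pi\in E$ we put
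\[
\mu_Y(\pi)=\tfrac12(1+\theta)\,w_Y(\pi+\rho)-2\rho_K .
\]

\subsection{States}
An affine root is a function $a=\alpha^\vee-n$ on $E$, with $\alpha\in\Delta$
and $n\in\ZZ$. Its zero set is a \emph{wall}, and $s_a$ is the reflection in
it. The group $\tW=W\ltimes P$ permutes the walls and the alcoves. We write
$t_\pi$ for translation by $\pi$, and $A_0$ for the dominant alcove at $0$.

\begin{definition}
For $Y\in\cY$ let $\rho_Y$ be the half sum of a positive system of real roots.
A \emph{state} is a pair $x=(Y,\xi)$ with
$\xi\in(P+\rho_Y)/(1-\theta_Y)P$. We put $\theta_x=\theta_Y$ and
\[
\zeta_x(p)=\tfrac12(1+\theta_x)(p-\xi),\qquad \sigma_x(p)=p-2\zeta_x(p)
\qquad(p\in E).
\]
\end{definition}

The group $\tW$ acts on states, affinely on $\xi$ and through $W$ on $Y$. The
involution $\sigma_x$ permutes the walls, since $(1+\theta_x)\xi\in P$.

Suppose we cross a wall $a=0$ from an alcove on which $a<0$, at a point $p$
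inside a facet. The number $\pa{\zeta_x(p)}{\alpha^\vee}=-\frac12a(\sigma_xp)$
has constant sign on the facet. We call the wall an \emph{ascent} for $x$ if
this number is positive, and a \emph{descent} if it is negative. It is zero
exactly when $a\circ\sigma_x=\pm a$, that is, in the following two cases.
\begin{itemize}
\item The root $\alpha$ is real. We call the wall \emph{even} or \emph{odd}
according to the parity of the integer $a(\xi)$.
\item The root $\alpha$ is imaginary and $a(\xi)=0$. We call the wall
\emph{compact} or \emph{noncompact} according to the type of $\alpha$.
\end{itemize}
These last four types do not depend on the facet. At an even or compact wall
we have $s_ax=x$.

Let $a$ be odd for $x=(Y,\xi)$. Choose the representative $\xi$ with
$a(\xi)=1$, and choose a positive system of real roots in which $\alpha$ is
simple. Let $\rho_Y$ be its half sum and $\rho'$ the half sum of its roots
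orthogonal to $\alpha$. Define
\[
c_a(x)=\{(Y',\xi'):Y'\in c_\alpha(Y)\},\qquad \xi'=\xi-\rho_Y+\rho'.
\]
If $a$ is noncompact for $x'$, let $c_a(x')$ be the set of those $x$ for which
$a$ is odd and $x'\in c_a(x)$.

\begin{lemma}\label{lem:cayley}
Let $a$ be odd for $x$ and let $x'\in c_a(x)$.
\begin{enumerate}[label=(\roman*)]
\item The set $c_a(x)$ is independent of the choices and equals $c_{-a}(x)$.
Moreover $wc_a(x)=c_{wa}(wx)$ for $w\in\tW$.
\item The wall is noncompact for $x'$, and
$\zeta_{x'}(p)=\zeta_x(p)+\frac12a(p)\alpha$. Both $c_a(x)$ and $c_a(x')$ are
stable under $s_a$.
\item Let $\delta\perp\alpha$ be real. Then $\pa{\xi-\xi'}{\delta^\vee}$ is
odd if and only if $\alpha^\vee+\delta^\vee$ is a coroot.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\pi\in P$ we have
$(1-\theta_{x'})\pi=(1-\theta_x)\pi-\pa\pi{\alpha^\vee}\alpha$, and adding
$(1-\theta_x)\pi$ to $\xi$ adds $2\pa\pi{\alpha^\vee}$ to $a(\xi)$. So a
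representative with $a(\xi)=1$ exists, and it is unique modulo
$(1-\theta_{x'})P$. Another positive system changes $\rho_Y-\rho'$ by a sum of
terms $\gamma+s_\alpha\gamma=(1-\theta_{x'})\gamma$. For $-a$ we may use the
reflected positive system and the representative $\xi-(1-\theta_x)\pi$, where
$\pa\pi{\alpha^\vee}=1$. This changes $\xi'$ by $-(1-\theta_{x'})\pi$. Thus
(i) holds. Part (ii) follows from (i), $a(\xi')=0$ and
$\xi-\xi'\in E^{-\theta_x}$.

For (iii), choose the positive system so that $\delta>0$ and the plane of
$\alpha,\delta$ is spanned by simple real roots. Then
$\pa{\rho'}{\delta^\vee}=1$, and $\pa{\rho_Y}{\delta^\vee}$ is the height of
$\delta^\vee$ in a system of rank two. This height is $2$ if
$\alpha^\vee,\delta^\vee$ are short coroots in $B_2$. Otherwise it is $1$, $3$
or $5$.
\end{proof}

\subsection{Walks}
Let $\lambda\in P$ be dominant. Fix a segment from a point of $-A_0$ to a
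point of $A_0+\lambda$ which meets one wall at a time. It puts a total order
on the affine roots $\alpha^\vee-n$ with $\alpha>0$ and
$0\le n\le\pa\lambda{\alpha^\vee}$.

\begin{definition}
A \emph{walk of shape $\lambda$ from $x$ to $y$} begins with the state $w_0x$,
makes one move at each of these walls in turn, and ends with the state
$t_\lambda y$. If the current state is $z$, a \emph{pass} keeps $z$, a
\emph{fold} replaces it by $s_az$, and a \emph{Cayley move} replaces it by a
chosen element of $c_a(z)$. Table~\ref{tab:moves} lists the permitted moves
and their scores. The walk is \emph{admissible} if its total score is $N$.
\end{definition}

\begin{table}[ht]
\begin{tabular}{|l|c|c|c||l|}\hline
wall & pass & fold & Cayley & $Rx$\\\hline
ascent & $0$ & & & $x$\\
descent & $0$ & $1$ & & $x+(v-v^{-1})s_ax$\\
even & & $1$ & & $vx$\\
odd & $-1$ & & $0$ & $v^{-1}x+\kappa c_a(x)$\\
noncompact & & $1$ & $0$ & $-v^{-1}x+(v-v^{-1})s_ax+\kappa c_a(x)$\\
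compact & & & & $-v^{-1}x$\\\hline
\end{tabular}\medskip
\caption{Scores of the moves; a blank means that the move is not permitted.
The last column is used in Section~\ref{sec:bound}.}\label{tab:moves}
\end{table}

A state $x$ is \emph{final} if for each simple root $\alpha$ the wall
$-\alpha^\vee=0$, crossed from $A_0$, is a descent, even or noncompact.
Equivalently, $\zeta_x(0)$ is dominant, and each simple root
$\alpha\perp\zeta_x(0)$ is noncompact, or real with $\pa\xi{\alpha^\vee}$
even, or complex with $\theta_x\alpha>0$. Let $\cS$ be the set of final
states.

Let $x=(Y,\xi)$ be final. Choose an irreducible component of the real roots of
$Y$, let $\gamma_1\in\Delta^+$ be its root with the highest coroot, and
replace $Y$ by an element of $c_{\gamma_1}(Y)$. Repeat until no real root is
left. This gives a \emph{cascade} $\gamma_1,\dots,\gamma_r$ and an element
$Y'\in\cY$. We put
\begin{equation}\label{eq:wt}
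\wt(x)=\mu_{Y'}\bigl(\zeta_x(0)-\tfrac12(\gamma_1+\dots+\gamma_r)\bigr).
\end{equation}
Proposition~\ref{prop:wt} will show that $Y'$ is closed and that $\wt(x)$ is
independent of the choices.

\subsection{The affine Hecke algebra}
Let $\cO=\RR[[v^{-1}]]$. The Hecke algebra of $\tW$ over $\RR((v^{-1}))$ has a
basis $H_w$, with $H_wH_{w'}=H_{ww'}$ when the lengths add, and
$(H_s-v)(H_s+v^{-1})=0$ for the reflections $s$ in the walls of $A_0$. We
write $H_\alpha=H_{s_\alpha}$ for simple $\alpha$. We recall some facts from
\cite{NR03}, transported by the anti-involution $H_w\mapsto H_{w^{-1}}$.

The elements $X^\pi=H_{t_{-\pi}}$, $\pi$ dominant, extend to a homomorphism
$\pi\mapsto X^\pi$ on $P$. We identify $\ZZ[P]$ with its image. Then the
characters $\chi_\lambda$ of the $V(\lambda)$ are central, and
\[
fH_\alpha-H_\alpha s_\alpha(f)=(v-v^{-1})\frac{f-s_\alpha f}{1-X^{-\alpha}}.
\]
For a set $J$ of simple roots put
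$\be_J=\sum_{W_J}v^{\ell(w)}H_w/\sum_{W_J}v^{2\ell(w)}$, and write $\be$ when
$W_J=W$. This idempotent commutes with $\cO[P]^{W_J}$, and
$\be_JH_\alpha=v\be_J$ for $\alpha\in J$. Hence
\begin{equation}\label{eq:dem}
v^{-1}\be fH_\alpha\in\be\,\bigl(D_\alpha f+v^{-1}\cO[P]\bigr),\qquad
D_\alpha f=\frac{f-X^{-\alpha}s_\alpha f}{1-X^{-\alpha}}.
\end{equation}
Macdonald's formula states that $\be_JX^\pi\be_J=g^J_\pi\be_J$ for $\pi\in P$,
where
\begin{equation}\label{eq:mac}
g^J_\pi=\frac1{\sum_{W_J}v^{-2\ell(w)}}\sum_{w\in W_J}
w\Bigl(X^\pi\prod_{\alpha\in\Delta_J^+}
\frac{1-v^{-2}X^{-\alpha}}{1-X^{-\alpha}}\Bigr)\in\cO[P]^{W_J}.
\end{equation}
Modulo $v^{-1}$ this is Weyl's character formula.

\section{Wall operators and the bound on the score}\label{sec:bound}

Let $\cM$ be the $\RR((v^{-1}))$-vector space with the states as an
orthonormal basis. Put $\kappa=(1-v^{-2})^{1/2}\in1+v^{-1}\cO$. To each
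crossing from an alcove to an adjacent one we attach the operator $R$ of
Table~\ref{tab:moves}, where $c_a(x)$ stands for the sum of its elements. This
construction is $\tW$-equivariant. If $s$ is the reflection in a wall of
$A_0$, let $H_s=s\circ R$, with $R$ the operator from $A_0$ to $sA_0$. If $w$
stabilizes $A_0$, let $H_w=w$.

\begin{proposition}\label{prop:hecke}
These operators make $\cM$ a module over the affine Hecke algebra.
\end{proposition}

The proof is in Appendix~\ref{app}. By Lemma~\ref{lem:cayley}(ii) each $H_s$
is symmetric, so the transpose of $H_w$ is $H_{w^{-1}}$. By equivariance, the
product of the operators $R$ along a segment from $A_0$ to $wA_0$ is
$w\circ H_{w^{-1}}$. Let $n_\lambda=t_{-\lambda}w_0$, the longest element of
$Wt_{-\lambda}W$. Then the product along a segment from $-A_0$ to
$A_0+\lambda$ is
\begin{equation}\label{eq:product}
t_\lambda\circ H_{n_\lambda}\circ w_0 .
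\end{equation}

When we expand a product of operators $R$, we get a sum over sequences of
moves. Besides the permitted moves there are the terms $-v^{-1}x$. We call
them \emph{negative passes} and give them the score $-1$. A sequence with
total score $e$ and $j$ negative passes contributes an element of
$(-1)^jv^e(1+v^{-1}\cO)$.

\begin{proposition}\label{prop:bound}
Along any segment which meets one wall at a time, a sequence of moves with $j$
negative passes has total score at most $N-2j$.
\end{proposition}

\begin{proof}
After moving the end points slightly, we may assume that the direction of the
segment is regular, and that the segment meets the hyperplanes
$\pa p{\gamma^\vee+\gamma'^\vee}=n$ ($\gamma'\ne-\gamma$, $n\in\ZZ$) one at a
time and in its interior. Let $\Psi$ be the set of roots that are positive on
the direction, and put $o(\gamma)=\pm1$ for $\gamma\in\pm\Psi$. For a state
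$x=(Y,\xi)$ and a point $p$ off these hyperplanes define
\[
\epsilon_x(\gamma)=\begin{cases}
\sgn\sin\bigl(\pi\pa{p-\xi}{\gamma^\vee}\bigr)&\text{if $\gamma$ is real},\\
\sgn\pa{\zeta_x(p)}{\gamma^\vee}&\text{otherwise},\end{cases}
\qquad \Phi=\sum_{\gamma\in\Psi}\epsilon_x(\gamma).
\]
Then $|\Phi|\le N$, and the pair $\pm\gamma$ contributes
$o(\gamma)\epsilon_x(\gamma)$ to $\Phi$. It suffices to show that $\Phi$ does
not decrease between walls, that a permitted move of score $e$ raises it by at
least $2e$, and that a negative pass raises it by at least $2$. Below,
$a=\alpha^\vee-n$ with $\alpha\in\Psi$ is the wall being crossed.

\emph{Step 1: the state does not change.} A non-real root $\gamma$ changes
sign together with $\theta_x\gamma$. If the change is from $-1$ to $1$, then
$\gamma^\vee+\theta_x\gamma^\vee$ is positive on the direction, so
$o(\gamma)+o(\theta_x\gamma)\ge0$. Hence such changes do not lower $\Phi$. At
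a compact or noncompact wall $\epsilon_x(\alpha)$ itself goes from $-1$ to
$1$. At an even or odd wall only $\epsilon_x(\pm\alpha)$ changes, and $\Phi$
changes by $2$ or $-2$ respectively. This covers the motion between walls, all
passes, and the folds at even walls.

\emph{Step 2: a fold at a descent or a noncompact wall.} Let $\epsilon$ denote
the signs just before the wall. Just after the fold $\gamma$ has the sign
$\epsilon(s_\alpha\gamma)$. So $\Phi$ changes by
$-2\sum_{\gamma\in I}\epsilon(\gamma)$, where $I=\Psi\cap(-s_\alpha\Psi)$. The
involution $\gamma\mapsto\gamma'=-s_\alpha\gamma$ of $I$ fixes only $\alpha$,
and $\gamma^\vee+\gamma'^\vee$ is a positive multiple of $\alpha^\vee$. Just
before the wall $\pa{\zeta_x(p)}{\alpha^\vee}<0$. Hence $\epsilon(\alpha)=-1$,
and each pair $\gamma,\gamma'$ contains a root that is negative on
$\zeta_x(p)$. Such a root is not real and has the sign $-1$. Thus $\Phi$ rises
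by at least $2$.

\emph{Step 3: a Cayley move.} Let $a$ be odd for $x$ and let $x'\in c_a(x)$.
Across the wall $\epsilon_x(\alpha)$ goes from $1$ to $-1$, and
$\epsilon_{x'}(\alpha)$ from $-1$ to $1$. So the term of $\alpha$ is unchanged
by either of the moves $x\to x'$ and $x'\to x$. Let $\Phi^0$ be the sum of the
other terms; for $x$ it is the same on both sides. Both moves are covered by
the inequalities
\begin{equation}\label{eq:sandwich}
\Phi^0_{\rm before}(x')\le\Phi^0(x)\le\Phi^0_{\rm after}(x'),
\end{equation}
which we now prove.

At the crossing point $\zeta_x=\zeta_{x'}$, and by genericity this vector is
orthogonal only to the real roots of $x$. So the other roots contribute
equally to the three sums. Group the real roots $\gamma\ne\alpha$ of $x$ with
$c=\pa\alpha{\gamma^\vee}>0$ in pairs $\gamma$, $\gamma'=-s_\alpha\gamma$.
Since $\gamma^\vee+\gamma'^\vee=c\alpha^\vee$, the number
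$k=o(\gamma)+o(\gamma')$ is $0$ or $2$. By Lemma~\ref{lem:cayley}(ii) the pair
contributes $-k$ for $x'$ before the wall, and $k$ after it. On the wall
$\pa{p-\xi}{\alpha^\vee}$ is odd, so
$\epsilon_x(\gamma')=(-1)^{c+1}\epsilon_x(\gamma)$.

If $c$ is odd, the pair contributes $k\epsilon_x(\gamma)$ for $x$, and this
lies between $-k$ and $k$. If $c=2$, we add to the pair the real root
$\delta\perp\alpha$ with $\delta^\vee=\gamma^\vee-\alpha^\vee$. Exchanging
$\gamma$ and $\gamma'$ if necessary, we have $\delta\in\Psi$, so $o(\gamma)=1$
and $o(\gamma')=k-1$. Put $\epsilon=\epsilon_x(\gamma)$. Then
$\epsilon_x(\gamma')=\epsilon_x(\delta)=-\epsilon$, while
$\epsilon_{x'}(\delta)=\epsilon$ by Lemma~\ref{lem:cayley}(iii). The triple
therefore contributes $\epsilon-k$, $\epsilon-k\epsilon$ and $\epsilon+k$ to
the three sums. By the same lemma, the remaining real roots orthogonal to
$\alpha$ have the same sign for $x$ and $x'$. This proves \eqref{eq:sandwich}.
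\end{proof}

Call a vector or an operator \emph{bounded} if its coefficients lie in $\cO$.
Its \emph{limit} is its reduction modulo $v^{-1}$.

\begin{corollary}\label{cor:limit}
The operator $\be$ is bounded, and its limit is the orthogonal projection onto
$\RR\cS$. The operator $\chi_\lambda\be$ is bounded, and its limit $Z_\lambda$
satisfies
\[
\pa{Z_\lambda x}y=\#\{\text{admissible walks of shape $\lambda$ from $x$ to $y$}\}.
\]
Thus admissible walks go from final states to final states, and
$\chi_\lambda\mapsto Z_\lambda$ makes $\ZZ\cS$ an $R(G)$-module in which dual
representations act by transposed matrices.
\end{corollary}

\begin{proof}
The limit of $v^{-1}H_\alpha$ is the projection onto the span of the states
for which $-\alpha^\vee=0$ is a descent, even or noncompact. The limit of
$\be$ is that of $v^{-N}H_{w_0}$, which is a product of all these projections.

By Proposition~\ref{prop:bound}, $v^{-N}H_w$ is bounded for all $w\in\tW$.
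By the same proposition and \eqref{eq:product}, the limit $Z'_\lambda$ of
$v^{-N}H_{n_\lambda}$ counts admissible walks. Since
$X^\lambda H_w=H_{t_{-\lambda}w}$ for $w\in W$, the operator $X^\lambda\be$ is
bounded with limit $Z'_\lambda$. The relation
$H_\alpha H_{n_\lambda}=(v-v^{-1})H_{n_\lambda}+H_{s_\alpha n_\lambda}$ shows
that the image of $Z'_\lambda$ lies in $\RR\cS$. So $\be X^\lambda\be$ also
has the limit $Z'_\lambda$. By \eqref{eq:mac},
$\be X^\lambda\be=\sum_{\lambda'\le\lambda}c_{\lambda\lambda'}\chi_{\lambda'}\be$
with $c_{\lambda\lambda'}\in\delta_{\lambda\lambda'}+v^{-1}\cO$. Inverting
this triangular matrix, we see that $\chi_\lambda\be$ is bounded and
$Z_\lambda=Z'_\lambda$. Finally, $n_\lambda^{-1}=n_{-w_0\lambda}$.
\end{proof}

\section{Explicit computations in rank one}\label{sec:rankone}

For closed $Y$ and $\pi\in P$ put $x(Y,\pi)=(Y,-\pi)$. If $(1+\theta)\pi$ and
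$\eta\in P$ are dominant, every wall from $A_0$ to $A_0+\eta$ is an ascent for
this state. Hence
\begin{equation}\label{eq:shift}
X^\eta x(Y,\pi)=x(Y,\pi+\eta).
\end{equation}
Multiplying by a large power of $X^\rho$, we see that $X^\pi x(Y,0)$ depends
only on $\pi|_{T_K}$, and that it equals $x(Y,\pi)$ if $(1+\theta)\pi$ is
dominant.

The element $X^\rho$ is a root of $\prod_{w\in W}(t-X^{w\rho})\in R(G)[t]$,
whose constant term is $1$. It follows that
\begin{equation}\label{eq:one}
1\in\sum_{k\ge k_0}R(G)\,X^{k\rho}\qquad\text{for every }k_0.
\end{equation}
The state $x(Y,\pi)$ is final when $(1+\theta)\pi$ is strictly dominant. So
\eqref{eq:one} and Corollary~\ref{cor:limit} show that $\be f\,x(Y,0)$ is
bounded for all $f\in\ZZ[P]$, with limit in $\ZZ\cS$. We denote this limit by
$\omega_Y(f)$. The map $\omega_Y$ is $R(G)$-linear and factors through
$R(T_K)$, and
\begin{equation}\label{eq:generic}
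\omega_Y(X^\pi)=x(Y,\pi)\quad\text{if $(1+\theta)\pi$ is strictly dominant.}
\end{equation}

Let $J$ be a $\theta$-orbit of simple roots and $\eta_J$ the sum of the
fundamental weights outside $J$. Write $x[k]=t_{-k\eta_J}x$.

\begin{lemma}\label{lem:local}
Let $\theta_x\in W_J\theta$, and let $\pi\in P$ be dominant for $J$. For large
$k$ we have $X^\pi x[k]=t_{-\pi}R^Jx[k]$. Here $R^J$ is the product of the
operators $R$ along a generic segment from $p\in A_0$ to $p+\pi$, taken only
over the walls with roots in $\Delta_J$.
\end{lemma}

\begin{proof}
Choose $k'\ge0$ with $\pi+k'\eta_J$ dominant, and expand
$X^{\pi+k'\eta_J}x[k]$ along the segment from $p$ to $p+\pi+k'\eta_J$. By
induction, each state $y$ that occurs has $\theta_y\in W_J\theta$, and
$\zeta_y-k\eta_J$ is bounded on the segment independently of $k$. So the walls
with roots outside $\Delta_J$ are ascents. The types of the other walls depend
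only on the projection of the crossing point to the span of $J$. In the same
way $X^{k'\eta_J}$ acts as $t_{-k'\eta_J}$ on $t_{-\pi}R^Jx[k]$, and we cancel
it.
\end{proof}

\begin{proposition}\label{prop:rankone}
Let $Y$ be closed, $\alpha$ simple, $\alpha'=\theta\alpha$ and $\pi\in P$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha$ is compact, then
$\omega_Y(X^\pi)=-\omega_Y(X^{s_\alpha\pi})$.
\item If $\alpha\perp\alpha'$ and $\pi\perp\alpha'$, then
$\omega_Y(X^\pi)=-\omega_Y(X^{s_\alpha\pi-\alpha})$.
\item If $\gamma=\alpha+\alpha'$ is a root and $m=\pa\pi{\gamma^\vee}$, then
$\omega_Y(X^\pi)=-\omega_Y(X^{\pi-(2m+3)\alpha})$.
\item If $\alpha$ is noncompact, then
$\omega_{s_\alpha Y}(X^\pi)=\omega_Y(X^{s_\alpha\pi-\alpha})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $x=x(Y,0)$ and $J=\{\alpha,\alpha'\}$, and let $k$ be large.

(i) We have $H_\alpha x=-v^{-1}x$, so $\omega_YD_\alpha=0$ by \eqref{eq:dem}.
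Hence $\omega_Y$ vanishes on the $s_\alpha$-invariants.

(ii) Write $Y=KgT$. The element $\dot s_\alpha\theta_g(\dot s_\alpha)$ is fixed
by $\theta_g$, so $s_\alpha x=s_{\alpha'}x$. Both walls are descents, so
$H_\alpha x=H_{\alpha'}x$ and $\omega_YD_\alpha=\omega_YD_{\alpha'}$. For
$\pi\perp\alpha'$ this gives $\omega_Y(D_\alpha X^\pi)=\omega_Y(X^\pi)$. Now
use $D_\alpha X^\pi=-D_\alpha X^{s_\alpha\pi-\alpha}$.

(iii) Here $(G,K)=(SL_{2n+1},SO_{2n+1})$. Take coordinates
$e_n,\dots,e_{-n}$ with $\theta e_i=-e_{-i}$, $\alpha=e_1-e_0$ and
$\alpha'=e_0-e_{-1}$. The root $\gamma$ is noncompact and $s_\gamma Y=Y$, so
$c_\gamma(Y_1)=\{Y\}$ for some $Y_1$ whose real roots form $\Delta_J$. Let
$r=(Y_1,0)[k]$. Both walls of $J$ are even for $r$, so $\be_Jr=r$.

We apply Lemma~\ref{lem:local} to $X^{2e_1}r$. The walls are $\gamma^\vee-1$,
$\alpha^\vee-1$, $\gamma^\vee-2$, $\alpha^\vee-2$. For $r$ the first two are
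odd and the last two are even. After a Cayley move all later walls are
ascents, and $s_{\alpha'}$ exchanges the results of the two Cayley moves. Put
$y=x(Y,k\eta_J+e_1)$. Since $t_{-2e_1}r=r$ and
$s_{\alpha'}y=H_{\alpha'}^{-1}y$, we get
\[
(X^{2e_1}-1)\,r=\kappa(1+v^{-1}H_{\alpha'}^{-1})\,y .
\]
The element $X^{e_1}$ commutes with $H_{\alpha'}$. Apply $\be_JX^{je_1}$ and
write $g_j=g^J_{je_1}$. This gives
$(g_{j+2}-g_j)r=\kappa(1+v^{-2})\be_JX^{je_1}y$. Eliminating $r$ between $j=0$
and $j=-1$, we obtain
\[
\be_J\bigl((g_2-g_0)X^{-e_1}-(g_1-g_{-1})\bigr)y=0 .
\]
The limit of $g_j$ is the character of $S^j(\CC^3)$ for $j\ge0$, and it is $0$
for $j=-1$. On $T_K$ we have $X^{e_0}=1$ and $X^{e_{\pm1}}=X^{\pm\alpha}$, so
there the bracket has the limit $X^{-2\alpha}+X^{-3\alpha}$. Hence $\omega_Y$
vanishes on $\ZZ[P]^{W_J}(X^{-\alpha}+X^{-2\alpha})$. On $T_K$ the element
$X^\pi+X^{\pi-(2m+3)\alpha}$ lies in this set, because
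$X^{m\alpha}+X^{-(m+3)\alpha}$ is $X^{-\alpha}+X^{-2\alpha}$ times an integral
polynomial in $X^\alpha+1+X^{-\alpha}$.

(iv) Put $x_+=x[k]$ and $x_-=s_\alpha x_+$. These states are distinct, since
$w_{s_\alpha Y}=w_Ys_\alpha$. By Lemma~\ref{lem:LV} the set
$c_{\alpha^\vee}(x_+)$ is then a single state $y$, so
$t_{-\alpha}y=s_\alpha y=y$. Table~\ref{tab:moves} gives
$\kappa y=H_\alpha^{-1}x_++v^{-1}x_-$. For $y$ the wall $\alpha^\vee-1$ is
even and $\alpha^\vee-2$ is odd. So Lemma~\ref{lem:local} gives
$X^\alpha y=y+v\kappa(x_++x_-)$, and therefore
\[
(X^\alpha-1)(H_\alpha^{-1}x_++v^{-1}x_-)=v\kappa^2(x_++x_-).
\]
Apply $v^{-1}\be fX^{-k\eta_J}$, use $H_\alpha^{-1}=H_\alpha-v+v^{-1}$ and
\eqref{eq:dem}, and take the limit. Since
$(D_\alpha-1)\bigl(f(X^\alpha-1)\bigr)=f+X^{-\alpha}s_\alpha f$, the result is
\[
\omega_Y(f+X^{-\alpha}s_\alpha f)=\omega_Y(f)+\omega_{s_\alpha Y}(f).\qedhere
\]
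\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $\chi^K_\mu$ be the character of $U(\mu)$. These characters form an
orthonormal basis of $R(K)$. When a weight of $T$ is added to a weight of
$T_K$, we mean its restriction.

\begin{proposition}\label{prop:iso}
There is an injection $\mu\mapsto x_\mu$ of the dominant weights of $K$ into
$\cS$ such that $\chi^K_\mu\mapsto x_\mu$ is $R(G)$-linear. If
$\mu=\mu_Y(\pi)$ with $(1+\theta)\pi$ strictly dominant, then
$x_\mu=x(Y,\pi)$.
\end{proposition}

\begin{proof}
For closed $Y$ define an $R(G)$-linear map $\Omega_Y:R(T_K)\to\ZZ\cS$ by
$\Omega_Y(X^{\mu_Y(\pi)})=\omega_Y(X^\pi)$. The root hyperplanes of $G$ cut
the dominant chamber of $K$ into chambers $w_YC$, one for each closed $Y$,
where $C$ is the dominant cone of $G$ in $E^\theta$. The walls of $w_YC$
correspond to the $\theta$-orbits $\{\alpha,\alpha'\}$ of simple roots.

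If $\alpha$ is noncompact, the neighbouring chamber belongs to $s_\alpha Y$,
and Proposition~\ref{prop:rankone}(iv) says that
$\Omega_{s_\alpha Y}=\Omega_Y$. In the cases (i), (ii), (iii) the wall is a
wall of $K$. Its simple root is $w_Y\alpha|_{T_K}$, and its simple coroot is
$w_Yh$ with
\[
h=\alpha^\vee,\qquad \alpha^\vee+\alpha'^\vee,\qquad 2(\alpha^\vee+\alpha'^\vee)
\]
respectively. The value of $\mu_Y(\pi)+\rho_K$ on this coroot is $\pa\pi h$
plus $0$, $1$, $3$ respectively. In (ii) every character of $T_K$ has a
representative $\pi\perp\alpha'$. So in each case the proposition says that
$\Omega_Y(X^\mu)=-\Omega_Y(X^{s(\mu+\rho_K)-\rho_K})$, where $s$ is the
reflection in the wall.

Thus $\Omega_Y$ does not depend on $Y$, and it is alternating for the shifted
action of the Weyl group of $K$. By Weyl's formula it induces an $R(G)$-linear
map $\Omega:R(K)\to\ZZ\cS$ with $\Omega(\chi^K_\mu)=\Omega_Y(X^\mu)$.

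We claim that $b(f,f')=\pa{\Omega f}{\Omega f'}-\pa f{f'}$ vanishes. For
$\chi\in R(G)$ with dual $\chi^*$ we have $b(\chi f,f')=b(f,\chi^*f')$. Call a
dominant $\mu$ \emph{generic} if $\mu=\mu_Y(\pi)$ with $(1+\theta)\pi$
strictly dominant. By \eqref{eq:generic}, $b$ vanishes on pairs of generic
characters. Each dominant $\mu$ lies in the closure of some $w_YC$, and then
$\mu+kw_Y\rho$ is generic for $k\ge k_0$, where $k_0$ does not depend on
$\mu$. By \eqref{eq:one}, fix a finite sum $1=\sum_{k\ge k_0}f_kX^{k\rho}$
with $f_k\in R(G)$. Applying $w_Y$ and Weyl's formula, we get
$\chi^K_\mu=\sum_kf_k\chi^K_{\mu+kw_Y\rho}$. Suppose that $\mu'$ is dominant
and that all the products $f_k^*X^{\mu'}$ involve only generic weights. Then
\[
b(\chi^K_\mu,\chi^K_{\mu'})
=\sum_kb(\chi^K_{\mu+kw_Y\rho},f_k^*\chi^K_{\mu'})=0\qquad\text{for all }\mu.
\]
This applies to $\mu'=\nu+k\rho$ for any $\nu$ and all large $k$. By
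\eqref{eq:one} these $\chi^K_{\mu'}$ generate $R(K)$ over $R(G)$, so $b=0$.

It follows that $\Omega(\chi^K_\mu)=\pm x_\mu$ for distinct states
$x_\mu\in\cS$. For large $k$ the weight $\mu+k\rho$ is generic, and
$U(\mu+k\rho)$ occurs in $V(k\rho)\otimes U(\mu)$. Hence
$\pa{Z_{k\rho}\Omega(\chi^K_\mu)}{x_{\mu+k\rho}}>0$. The entries of
$Z_{k\rho}$ are nonnegative, so the sign is $+$.
\end{proof}

\begin{proposition}\label{prop:wt}
Let $x$ be final. For any choice of the cascade, $Y'$ is closed, $\wt(x)$ is
dominant, and $x=x_{\wt(x)}$.
\end{proposition}

\begin{proof}
Let $\lambda=k\rho$ with $k$ large, and use a generic segment that passes
through $A_0$. We first construct an admissible walk from $x$. Since $Z_0x=x$,
there are $N$ folds which lead from $w_0x$ in $-A_0$ to $x$ in $A_0$. After
them the function $\Phi$ of Proposition~\ref{prop:bound} has its largest value
$N$. As long as $\Phi=N$, every positive root has the sign $1$, so the next
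wall is an ascent or is odd. We pass at the ascents and make a Cayley move at
each odd wall. These moves have score $0$, so $\Phi$ stays equal to $N$.

Each Cayley move takes place at a wall $\gamma^\vee=1$, where $\gamma$ is the
first of the current positive real roots to reach the value $1$. So
$\gamma^\vee$ is highest in its component. Transforms in different components
commute, so we may let the walk realize the given cascade and the given $Y'$.
At the end there are no real roots, and the $\theta_{Y'}$-fixed vector $\zeta$
is strictly dominant. Hence $Y'$ is closed. By Lemma~\ref{lem:cayley}(ii) the
walk goes from $x$ to $x(Y',\pi+\lambda)$, where $\mu_{Y'}(\pi)=\wt(x)$.

Put $w=w_{Y'}$. For large $k$ we have
$x(Y',\pi+\lambda)=x_{\wt(x)+w\lambda}$. So $x$ occurs in
$Z_{-w_0\lambda}x_{\wt(x)+w\lambda}$, and therefore $x=x_\mu$ for some $\mu$.
Moreover $U(\wt(x)+w\lambda)$ occurs in $V(\lambda)\otimes U(\mu)$. Hence
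$\wt(x)+w\lambda-\mu$ is the restriction of a weight of $V(\lambda)$. In other
words $\mu=\mu_{Y'}(\pi+\tau)$, where $\tau$ is a sum of positive roots. The
type $U(\mu+w\lambda)$ also occurs in $V(\lambda)\otimes U(\mu)$. So there is
a second admissible walk, from $x$ to $x(Y',\pi+\tau+\lambda)$.

It remains to show that $\tau=0$. For a state $y$ and an alcove $A$ put
\[
l(y,A)=d(A,\sigma_yA)+\dim E^{\theta_y},
\]
where $d$ counts separating walls. This function is $\tW$-invariant, so a fold
does not change it. A pass from $A$ to $A'$ raises it by at most $2$. Equality
holds at an ascent, because there $\sigma_yA$ and $\sigma_yA'$ lie on the same
side of the wall as $A$. A Cayley move replaces $\sigma_y$ by $\sigma_ys_a$
and changes each of the two terms by $\pm1$; at an odd wall both rise. An
admissible walk has at least $N$ folds. Our first walk has exactly $N$, and it
raises $l$ by $2$ at every other wall. So it ends with the largest possible
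value of $l$. But
\[
l(x(Y',\eta),A_0)=N+\dim E^\theta+4\pa\eta{\rho^\vee}
\]
whenever $(1+\theta)\eta$ is dominant. Comparing the two walks gives
$\pa\tau{\rho^\vee}\le0$, so $\tau=0$.
\end{proof}

\begin{theorem}\label{thm:main}
The map $\wt$ is a bijection from $\cS$ onto the dominant weights of $K$, with
inverse $\mu\mapsto x_\mu$. For every choice of the segment, the multiplicity
of $U(\mu)$ in $V(\lambda)\otimes U(\nu)$ is the number of admissible walks of
shape $\lambda$ from $x_\nu$ to $x_\mu$.
\end{theorem}

\begin{proof}
The first assertion follows from Propositions~\ref{prop:iso} and
\ref{prop:wt}. By Proposition~\ref{prop:iso} the multiplicity is
$\pa{Z_\lambda x_\nu}{x_\mu}$, and Corollary~\ref{cor:limit} identifies this
with the number of walks.
\end{proof}

For given $Y$ and $\mu$, formula \eqref{eq:wt} determines $(1+\theta_Y)\xi$.
So $x_\mu$ is found among finitely many candidates. We now find $x_0$ for the
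pairs of \cite{WYZ23}.

\section{The exceptional quaternionic cases}\label{sec:quat}

Let $(\fg,\fk)$ be exceptional quaternionic. The following root data can be
read from \cite{WYZ23}. The real roots of $\fh=\mathfrak a+\fh_\fm$ generate a
subalgebra $\fs$ with Cartan subalgebra $\mathfrak a$. It has type $D_4$ for
$E_6,E_7,E_8$, and $\fs=\fg$ for $F_4,G_2$. The imaginary roots are the roots
of $\fm$, and they are compact. They are $\pm\alpha_2,\pm\alpha_5,\pm\alpha_7$
in the Satake diagram of $E_7$, they form a $D_4$ in $E_8$, and there are none
in the other types. So the half sums $\rho_\fs$ and $\rho_\fm$ are integral
weights of $\fg$.

Order the non-real roots by a generic real linear form on $\fh_\fm$ close to
$\rho_\fm$, and order the real roots arbitrarily. This positive system for
$\fh$ defines an element $Y_0\in\cY$.

\begin{theorem}\label{thm:quat}
We have $x_0=(Y_0,-\rho_\fm)$. Hence the multiplicity of
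$\Gamma_m\boxtimes U_{\fm_c}(\nu)$ in $V(\lambda)$ is the number of admissible
walks of shape $\lambda$ from $(Y_0,-\rho_\fm)$ to a state of weight
$\frac m2\beta+\nu$.
\end{theorem}

\begin{proof}
For $x=(Y_0,-\rho_\fm)$ the vector $\zeta_x(0)=\rho_\fm$ is dominant, and it
is orthogonal to no imaginary root. The real walls through $0$ are even, and
$\theta_x$ preserves the positive complex roots. So $x$ is final, and by
Theorem~\ref{thm:main} we need only show that $\wt(x)=0$.

Let $\fh_\fm+\fs+\fu$ be the $\theta$-stable parabolic subalgebra defined by
the ordering. The cascade lies in $\fs$, and $2w_{Y'}^{-1}\rho_K$ is the sum
of the positive compact roots of $Y'$. Those in $\fu$ add up to the trace of
$\fh_\fm+(\fs\cap\fk)$ on $\fu\cap\fk$. This trace vanishes on the semisimple
algebra $\fs\cap\fk$. On $\fh_\fm$ it equals $\rho_\fu+\rho_\fm$, since each
imaginary root and each pair of complex roots of $\fh$ in $\fu$ contributes
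one weight to $\fu\cap\fk$. As $\rho=\rho_\fu+\rho_\fs$, the equation
$\wt(x)=0$ becomes
\begin{equation}\label{eq:split}
\rho_\fs-\tfrac12\textstyle\sum_i\gamma_i
=\text{the sum of the positive compact roots in $\fs$}.
\end{equation}

A Cayley transform in $\gamma$ makes $\gamma$ noncompact. It changes the type
of an imaginary root $\delta$ exactly when $\gamma\pm\delta$ are roots
\cite[Proposition~6.72]{Kna02}. Hence all $\gamma_i$ are noncompact for $Y'$,
except $e_1$ and $e_3$ in type $F_4$. In each case two gradings of the roots
of $\fs$ are compatible with this. They are listed in Table~\ref{tab:cascade},
and both satisfy \eqref{eq:split}.
\end{proof}

\begin{table}[ht]\small
\begin{tabular}{|l|l|l|l|l|}\hline
$\fs$ & $\rho_\fs$ & cascade & positive compact roots & their sum\\\hline
$D_4$ & $(3,2,1,0)$ & $e_1\pm e_2,\ e_3\pm e_4$ & $e_1\pm e_3,\ e_2\pm e_4$
 & $(2,2,0,0)$\\
 & & & or $e_1\pm e_4,\ e_2\pm e_3$ & \\\hline
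$F_4$ & $\frac12(11,5,3,1)$ & $e_1,e_2,e_3,e_4$
 & $e_1,\ e_3,\ e_1\pm e_3,\ e_2\pm e_4,$ & $(5,2,1,0)$\\
 & & & $\frac12(e_1\pm e_3\pm(e_2+\varepsilon e_4))$ & \\\hline
$G_2$ & $35$ & $12,\ 10$ & $01,\ 23$\quad or\quad $11,\ 13$ & $24$\\\hline
\end{tabular}\medskip
\caption{Here $\varepsilon$ is a fixed sign. For $G_2$ the symbol $ij$ means
$i\alpha_1+j\alpha_2$, with $\alpha_1$ long.}\label{tab:cascade}
\end{table}

\begin{example}
Let $\fg=\fg_2$ and $\dim V(\lambda)=7$. Write $(ij,n)$ for the wall
$(ij)^\vee=n$. We can choose the segment so that it crosses the six walls
through $0$ first, and then
\[
(12,1),\quad(11,1),\quad(23,1),\quad(12,2),\quad(13,1),\quad(01,1).
\]
The first six walls are even and already give the score $N=6$. There are
exactly two admissible continuations. The first makes the Cayley move at
$(12,1)$ and passes the remaining walls; its weight is
$\frac12\beta+\frac12\alpha_2$. The second passes $(12,1)$, which costs $1$.
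It makes Cayley moves at $(11,1)$ and $(13,1)$, the latter chosen so that
$\alpha_2$ becomes noncompact, and it folds at $(01,1)$; its weight is
$\alpha_2$. Thus
$V(\lambda)|_\fk=(\Gamma_1\boxtimes\Gamma_1)\oplus(\Gamma_0\boxtimes\Gamma_2)$.
\end{example}

\appendix
\section{The Hecke relations}\label{app}

We use the following result of Lusztig and Vogan
\cite[\S1 and Lemma~3.5]{LV83}. Let $L$ be a connected reductive group with an
involution $\theta$. Consider the pairs of an $L^\theta$-orbit on the flag
variety of $L$ and an irreducible equivariant local system on it. They form a
basis of a module over the Hecke algebra of the Weyl group of $L$, with
generators satisfying $(U_s-q)(U_s+1)=0$. For $s=s_\alpha$, in terms of the
cross action $sx$ and the sum $c(x)$ of the Cayley transforms,
\begin{equation}\label{eq:LV}
U_sx=\begin{cases}
sx&\alpha\text{ complex},\ \theta_x\alpha>0,\\
(q-1)x+q\,sx&\alpha\text{ complex},\ \theta_x\alpha<0,\\
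qx&\alpha\text{ compact},\\
sx+c(x)&\alpha\text{ noncompact},\\
(q-1)x-sx+(q-1)c(x)&\alpha\text{ real, $\alpha^\vee(-1)$ acts trivially},\\
-x&\alpha\text{ real, $\alpha^\vee(-1)$ acts by $-1$}.
\end{cases}
\end{equation}
Here $\alpha^\vee(-1)$ acts on the fibre of the local system. The fourth and
fifth lines each combine the cases usually called types I and II. The Cayley
transform links two noncompact parameters to one real parameter in type I, and
one noncompact parameter to two real ones in type II.

\begin{lemma}\label{lem:LV}
Let $J$ be a set of simple roots. The operators $H_\alpha$, $\alpha\in J$,
satisfy the Hecke relations on the span of the states with
$\theta_x\Delta_J=\Delta_J$ and $\zeta_x(0)\perp J$. For such a state, if
$\alpha\in J$ is noncompact and $s_\alpha x\ne x$, then $c_{\alpha^\vee}(x)$
has one element.
\end{lemma}

\begin{proof}
Fix such a state $x=(KgT,\xi)$. Put $\zeta=\zeta_x(0)$ and let $L$ be the Levi
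subgroup of $J$; it is $\theta_g$-stable. The states obtained from $x$ by the
$H_\alpha$ have the same $\zeta$, and their first components are cosets $KglT$
with $l\in L$. These cosets correspond injectively to $L^{\theta_g}$-orbits on
the flag variety of $L$. The weight $2\zeta$ is a $\theta_g$-invariant
character of $L$. Let $L'\supset T'$ be the cover of $L\supset T$ with
character lattice $P+\ZZ\zeta$, that is, the identity component of
$\{(l,z):l^{2\zeta}=z^2\}$. The involution lifts to $L'$, fixing $z$, and its
fixed group maps onto $L^{\theta_g}$.

To a state $(Y,\xi)$ in this family attach $\Lambda=\xi-\rho_Y+\zeta$, where
$\rho_Y$ is formed with $\Delta^+$. Its class is a character of
$T'^{\theta_Y}$ with zero differential, so it defines an equivariant local
system on the orbit. This assignment is injective, since $\theta_Y$ fixes
$\zeta$. Let $\alpha\in J$. If $\alpha$ is not real, then $s_\alpha$ sends
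$\Lambda$ to $s_\alpha\Lambda$. If $\alpha$ is real, then
$\pa{\rho_Y}{\alpha^\vee}=1$, so the wall is odd exactly when $\Lambda$ is
trivial on $\alpha^\vee(-1)$. In that case we may take $\Lambda\perp\alpha$.
Our Cayley transforms then keep $\Lambda$, and $s_\alpha$ replaces it by
$\Lambda-\alpha$. These are the Cayley transforms and the cross action of
\eqref{eq:LV}, which proves the last assertion.

Put $q=v^2$, and multiply each basis vector in \eqref{eq:LV} by
$(-v)^{-d}\kappa^{-\dim E^{-\theta_x}}$, where $d$ is the dimension of its
orbit. In the new basis, a comparison of the six cases with
Table~\ref{tab:moves} gives $H_\alpha=v^{-1}(q-1-U_s)=-vU_s^{-1}$. These
operators satisfy the required relations.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hecke}]
The relations involving the stabilizer of $A_0$ hold by equivariance. On a
pair $x,sx$ formed by an ascent and a descent the quadratic relation is
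immediate. For the other types we conjugate the wall by $\tW$ to a simple wall
through $0$ and apply Lemma~\ref{lem:LV}.

Let $a,b$ be the affine roots of two walls of $A_0$ that meet, negative on
$A_0$, and let $\alpha,\alpha'$ be their roots. Let $p_0$ be a point inside
the common face. Let $\Pi$ be the plane of $\alpha,\alpha'$, let
$W'=\langle s_a,s_b\rangle$, and let $\Delta'\subset\Pi$ be the set of roots
of the walls through $p_0$. Denote by $z(x)$ the projection of $\zeta_x(p_0)$
to $\Pi$. It is $W'$-equivariant, and it is preserved by Cayley transforms in
the walls through $p_0$. So we may prove the braid relation for one $W'$-orbit
of $z$ at a time.

Suppose that $\gamma\in\Delta'$ is orthogonal to $z(x)$, and let $c$ be its
affine root through $p_0$. Then $c\circ\sigma_x$ vanishes at $p_0$, so
$\theta_x\gamma\in\Delta'$. This root is also orthogonal to $z(x)$. Hence
$c\circ\sigma_x=\pm c$ if $z(x)\ne0$, and $\theta_x\Pi=\Pi$ if $z(x)=0$.

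\emph{Case 1: $z\ne0$.} Let $z_0$ be the point of the orbit that is
nonnegative on $\alpha^\vee$ and $\alpha'^\vee$. Its stabilizer $W''$ is
trivial or is generated by $s_a$ or by $s_b$. The span $\cM_0$ of the states
with $z=z_0$ is a module over the Hecke algebra of $W''$. Every state in the
orbit is uniquely $wx$, with $z(x)=z_0$ and $w$ minimal in $wW''$. Let
$s\in\{s_a,s_b\}$. If $sw$ is again minimal, the wall of $s$ is an ascent for
$wx$ when $sw>w$, and a descent when $sw<w$. Otherwise $sw=ws''$ with
$s''\in W''$. Then the type of the wall does not depend on the facet, and
$H_s(wx)=wH_{s''}x$ by equivariance. These are the formulas of the module
induced from $\cM_0$, so the braid relation holds.

\emph{Case 2: $z=0$ and $\Delta'=\Delta\cap\Pi$.} When $z=0$, the type of $a$
at $p$ involves $p$ only through the sign of
$\pa{p-p_0}{\theta_x\alpha^\vee}$, and $\theta_x\alpha\in\Delta'$. So the two
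operators depend only on the pair $(a,b)$. An element of $\tW$ carries
$(-a,-b)$ to a pair of simple coroots, and Lemma~\ref{lem:LV} applies.

\emph{Case 3: $z=0$ and $\Delta'\ne\Delta\cap\Pi$.} Then $\Delta\cap\Pi$ has
type $B_2$ or $G_2$. An imaginary root $\gamma\in\Pi$ satisfies
$\pa{p_0}{\gamma^\vee}=\pa\xi{\gamma^\vee}\in\ZZ$, so it lies in $\Delta'$.
Every reflection of $B_2$ or $G_2$ fixes a root. Hence $\theta_x|_\Pi$ is $-1$
or $-s_\gamma$ with $\gamma\in\Delta'$.

Suppose that $\Delta'$ has type $A_1\times A_1$. Then
$\delta^\vee=\frac12(\alpha^\vee+\alpha'^\vee)$ is a coroot with
$\delta\notin\Delta'$, so $a+b-2\delta^\vee$ is an odd constant. If
$\theta_x|_\Pi=-1$, it follows that exactly one of $a,b$ is even. If one of
the two roots is imaginary, the other wall is even, since a Cayley transform
in it would give a state with $z=0$ and involution trivial on $\Pi$. So
exactly one of the two walls is even for each state, and both operators
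preserve which one it is. On each of the two resulting subspaces one of the
operators is the scalar $v$. Hence they commute.

Finally, suppose that $G=G_2$ and $\Delta'$ has type $A_2$. Both for
$(G_2,SO_4)$ and for $(SL_3,SO_3)$, each of the involutions $-1$ and
$-s_\gamma$ belongs to exactly one $Y$. For $-s_\gamma$ the root $\gamma$ is
noncompact and $P^{-\theta_Y}=(1-\theta_Y)P$, so there is one state with
$z=0$. For $-1$ there are four states. They are distinguished by the parities
of $a$ and $b$, because $\alpha^\vee$ and $\alpha'^\vee$ span a sublattice of
odd index in the coroot lattice. The types, the action of $W'$ and the Cayley
transforms of these seven states are determined by this description. So the
two operators agree with those for $(SL_3,SO_3)$ at $p_0=0$, which are covered
by Case~2.
\end{proof}

\end{document}
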